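\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bD}{\mathbf D}
\newcommand{\bH}{\mathbf H}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bP}{\mathbf P}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Nrd}{Nrd}

\title[Stable rationality of large level]{Stably rational algebraic groups and complex varieties of arbitrarily large level}
\author{Claude}
\date{Autonomous unpublished manuscript}
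\keywords{Stable rationality, algebraic torus, Mori fibration, stably free module}
\subjclass[2020]{Primary 14E08; Secondary 20G15, 14E30}
\begin{document}
\maketitle
\begin{abstract}
The level of a stably rational variety $X$ is the least $s$ for which $X\times\Af^s$ is rational. We show that every non-negative integer is the level of an algebraic torus over $\Q$, and also the level of a smooth projective complex variety. The tori come from stably free modules over definite quaternion orders. Their level is bounded from below by following torus actions through Mori fibrations.
\end{abstract}

\section{Introduction}

How many variables may be needed to make a stably rational variety rational? We consider this question for linear algebraic groups over non-closed fields and for complex varieties. A degeneration argument leads from the first case to the second. The \emph{level} of a stably rational variety $X$ is the least $s$ such that $X\times\Af^s$ is rational.

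The non-rationality of an algebraic group is usually detected by $R$-equivalence, as in the work of Colliot-Th\'el\`ene and Sansuc \cite{CTS77} on tori and of Merkurjev \cite{Mer96} and Barry--Tignol \cite{BT19} on adjoint classical groups, or by the Picard module of a compactification \cite{Vos98}. These are stable invariants, so they give no information on the level. Voskresenski\u\i\ conjectured that every stably rational torus has level~$0$ \cite[p.~68]{Vos98}. Special cases were proved by Klyachko (see \cite{FvG16}), and the conjecture is recorded as open in \cite{FHY26}. We show that it fails even if any fixed number of extra variables is allowed:

\begin{theorem}\label{thm:tori}
Let $k$ be a Hilbertian field of characteristic~$0$, for instance a number field. For every $s\geq0$ there is a stably rational $k$-torus $T$ such that $T\times\Af^s$ is not rational.
\end{theorem}

Over $\C$, the first varieties of positive level were found by Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{BCSS85}. Their level is at most~$2$ by Shepherd-Barron \cite{SB04}. Recently Tschinkel and Zhang \cite{TZ26} constructed stably rational smooth cubic threefolds, and Gong and Xu \cite{GX26} proved that these have level at least~$2$. We know of no earlier example, over any field, whose level has been shown to exceed~$2$.

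\begin{theorem}\label{thm:complex}
For every $s\geq0$ there is a stably rational smooth projective complex variety $X$ such that $X\times\PP^s$ is not rational.
\end{theorem}

Multiplying by $\mathbf G_m$ or $\PP^1$ lowers a positive level by one. Hence in both settings every non-negative integer is a level. The two theorems are proved in Subsections~\ref{subsec:tori} and~\ref{subsec:complex}.
\medbreak

To describe the tori involved, let $M$ be the character lattice of a torus $T\neq1$, let $N$ be the dual lattice, and let $\Gamma\subset\operatorname{GL}(M)$ be the image of the Galois group.

\begin{dfn}\label{dfn:wide}
For $\beta\geq1$, the torus $T$ is \emph{$\beta$-wide} if
\begin{enumerate}
\item[(a)] $-1\in\Gamma$;
\item[(b)] there is $\sigma\in\Gamma$ such that $\sigma-1$ is an automorphism of $M$ and the order of $\sigma$ has no prime factor $\leq\beta$;
\item[(c)] $\max_{\gamma\in\Gamma}\langle\gamma m,v\rangle>\beta$ for all nonzero $m\in M$ and $v\in N$.
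\end{enumerate}
\end{dfn}

In Section~\ref{sec:main} we prove:

\begin{theorem}\label{thm:wide}
For every $s\geq0$ there is a number $\beta$ with the following property. Let $T$ be a $\beta$-wide torus over a field of characteristic~$0$, and let $X\dashrightarrow T$ be a dominant map whose geometric generic fibre is rationally connected of dimension at most~$s$. Then $X$ is not birational to any product $Y\times\Af^{s+1}$.
\end{theorem}

It is essential that $\beta$ does not depend on $\dim T$. The proof is a descent in the spirit of the Noether--Fano method (see \cite{CDK20} for that method on toric threefolds with symmetries), but what we modify at each step is an action of $T$ on the function field. If a linear system has a rather large Newton polytope for the given action, Section~\ref{sec:actions} produces a Fano fibration with fibres of dimension at most $s$ over a variety on which $T$ acts. Section~\ref{sec:lift} lifts an action from the base of such a fibration to its total space, with control on the polytope. Both steps rely on Birkar's boundedness theorems, applied to the fibres only. They are prepared in Sections~\ref{sec:laurent} and~\ref{sec:bound}. Stably rational wide tori are then found by counting stably free modules over quaternion orders, of the kind discovered by Swan \cite{Swa62}. Our constants are not explicit.

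\subsection*{Notation}
Base fields have characteristic~$0$. A \emph{function field} $K/E$ is a finitely generated regular extension, and a \emph{model} is a normal projective $E$-variety with function field $K$. We call $K/E$ rationally connected if its smooth models are geometrically so; this includes $K=E$. A \emph{place} is the order of vanishing along a prime divisor of a model. If $E\subset L\subset K$, a place $\nu$ of $K/E$ either is trivial on $L$, and is then a place of $K/L$, or restricts to $\mu e$ for a place $e$ of $L/E$ and an integer $\mu=\mu(\nu)\geq1$. In the second case we write $\nu\mid e$. Under an algebraic extension of constants a place splits into conjugate unramified places, and we pull back all data without changing notation.

A \emph{form} is a formal root of a nonzero rational pluricanonical form. For a form $\Theta$ we put $A_\Theta(\nu)=1+\nu(\Theta)$, and we extend $A_\Theta$ by homogeneity to positive multiples of places. This is the log discrepancy of $\nu$ for $(X,-\dv_X\Theta)$, on any model $X$. It does not change in finite extensions. For singularities of pairs we follow \cite{KM98}.

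The letters $T$, $M$, $N$, $\Gamma$, $\sigma$ keep the meaning above, and $d=\dim T$. We write $\chi^m$ for the character $m\in M$ and $\Omega$ for the invariant form on $T$ or on a $T$-torsor. A valuation $\nu$ determines a vector $v_\nu$ by $\nu(\chi^m)=\langle m,v_\nu\rangle$. For primitive $v\in N$, the \emph{toric place} $\nu_v$ is given by $\nu_v(\sum c_m\chi^m)=\min\{\langle m,v\rangle\mid c_m\neq0\}$. For a $\Gamma$-stable rational polytope $Q\subset M_\R$, let
\[
h_Q(v)=\max_{m\in Q}\langle m,v\rangle,\qquad \lambda(Q)=\min_{0\neq v\in N}h_Q(v).
\]
Suppose $T$ is $\beta$-wide over $k$. Then $Q=-Q$, and $0$ is interior to $Q$ unless $Q=\{0\}$, because $M_\Q$ is irreducible. Condition~(c) gives
\begin{equation}\label{eq:small}
Q\cap M=\{0\}\qquad\text{if $\lambda(Q)\leq\beta$.}
\end{equation}
The torus remains $\beta$-wide over every function field $k'/k$. We also write $\sigma$ for a lift of $\sigma$ to the absolute Galois group of $k'$ whose supernatural order has no prime factor $\leq\beta$. It acts trivially on every Galois set with at most $\beta$ elements.

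\section{Laurent polynomials and log discrepancies}\label{sec:laurent}

In this section the base field $k_0$ is algebraically closed and $\Gamma$ plays no role.

Let $L/k_0$ be a function field and $\nu$ a place of $L(M)/k_0$. Write $\nu|_L=\mu e$, with $\mu=0$ if $\nu$ is trivial on $L$. The integer
\[
\tau(\nu)=A_{\omega\wedge\Omega}(\nu)-\mu A_\omega(e)
\]
does not depend on the form $\omega$ of $L$. The following estimate uses Frobenius splitting, as in the comparison of $F$-pure and log canonical thresholds \cite{TW04}.

\begin{lemma}\label{lem:frob}
Let $f=\sum c_m\chi^m\in L[M]$ be nonzero with Newton polytope $P$, and let $a>0$ satisfy $a(P-P)\cap M=\{0\}$. Then
\[
\nu(f)\leq\min_m\nu(c_m\chi^m)+\tau(\nu)/a.
\]
\end{lemma}

\begin{proof}
Choose a transcendence basis $(y_i)$ of $L$; if $\mu>0$, take for it local coordinates at a general point of $e$, one of them an equation of $e$. For $\eta=\bigwedge_i(dy_i/y_i)\wedge\Omega$ we then have $\tau(\nu)=A_\eta(\nu)$. Dividing $f$ by one of its terms, we may assume that $c_0=1$, that the minimum is $0$, and that $0$ is a vertex of the convex hull of the exponents where the minimum is attained.

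Spread out the data over a finitely generated ring and reduce modulo a general maximal ideal. This preserves the orders along $\nu$ of $f$, of its terms and of $\eta$, and $(y_i)$ remains a separating transcendence basis. We may thus assume that $k_0$ is perfect of characteristic $\ell>0$. Let $q=\ell^j$ and $n=\lfloor aq\rfloor$. The constant term $c$ of $f^n$ is $1$ plus terms of positive value, so $\nu(c)=0$. The other exponents of $f^n$ lie in $qa(P-P)$, hence not in $qM$. Therefore the $j$-th iterate of the Cartier operator sends $c^{-1}f^n\eta$ to $\eta$. This iterate is $q^{-1}$-linear and preserves regularity along $\nu$, so
\[
\nu(\eta)>\frac{n\nu(f)+\nu(\eta)}q-1.
\]
Letting $j\to\infty$ gives $\tau(\nu)\geq a\nu(f)$.
\end{proof}

In particular $\tau(\nu)\geq0$, and if $\tau(\nu)=0$ then $\nu$ is the \emph{monomial place}
\[
(\mu e,v)\colon\ \sum c_m\chi^m\mapsto\min_m\bigl(\mu e(c_m)+\langle m,v\rangle\bigr),
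\]
where $(\mu,v)=(\mu,v_\nu)$ is primitive in $\Z\times N$.

The next lemma is an analogue for tori of continuous global generation on abelian varieties \cite{PP03}.

\begin{lemma}\label{lem:gen}
Let $K/k_0(M)$ be a function field, $\Theta$ a form of $K/k_0$, and $h$ the support function of a polytope with $0$ in its interior. Let $W$ be the $k_0(M)$-space of those $g\in K$ such that $A_\Theta(\nu)+\nu(g)>0$ for all places $\nu$ of $K/k_0(M)$. Then $W$ is spanned by elements $g$ for which there is $u\in M_\Q$ with
\[
A_\Theta(\nu)+\nu(g)-\langle u,v_\nu\rangle+h(v_\nu)>0\qquad\text{for all places $\nu$ of $K/k_0$.}
\]
\end{lemma}

\begin{proof}
Let $X$ be a smooth projective toric model of $k_0(M)$ and $A$ a very ample divisor. Choose an effective ample toric $\Q$-divisor $H$ so small that $\nu(H)\leq h(v_\nu)$ for all $\nu$, and then an integer $q$ such that $qH-dA$ is ample. The $q$-th power map $X\to X$ corresponds to $k_0(M)\subset k_0(\frac1qM)$ and pulls $H$ back to $qH$. Let $Z$ be a smooth model of $K'=K\otimes_{k_0(M)}k_0(\frac1qM)$ with a morphism $\pi$ to the upper copy of $X$, such that $D=\dv_Z\Theta+q\pi^*H$ has simple normal crossing support. Put $\mathcal F=\pi_*\cO_Z(\lceil D\rceil)$. Koll\'ar's vanishing theorem \cite[Th.~10.19]{Kol95} gives $H^i(X,\mathcal F(-iA))=0$ for $i>0$, so $\mathcal F$ is globally generated. Its generic fibre is $W\otimes k_0(\frac1qM)$.

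Every global section $g$ of $\mathcal F$ satisfies $A_\Theta(\nu)+\nu(g)+h(v_\nu)>0$ at all places of $K'$, because $(Z,\lceil D\rceil-D)$ is klt. These inequalities define a $k_0$-subspace of $K'$ stable under $\operatorname{Gal}(K'/K)$. It is spanned by eigenvectors $g\chi^{-u}$ with $g\in W$ and $u\in\frac1qM$.
\end{proof}

\section{Boundaries and Fano fibrations}\label{sec:bound}

In Sections~\ref{sec:bound}--\ref{sec:main}, all function fields carrying a boundary are rationally connected, and $\epsilon\in(0,\frac12]$ is rational. A quantity is \emph{bounded} if it has a bound depending only on $s$ and $\epsilon$.

A \emph{b-divisor} on $K/E$ is a formal sum $\bD=\sum\bD(\nu)\nu$ over the places, with rational coefficients, whose trace $\bD_X$ on each model $X$ is a finite sum. It is \emph{semiample} if it is the pull-back of a semiample $\Q$-divisor on some model. Equivalently, $\bD(\nu)=-\nu(U)/n$ for some $n\geq1$ and some nonzero finite-dimensional $E$-subspace $U\subset K$, where $\nu(U)=\min_{f\in U}\nu(f)$.

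\begin{dfn}
An \emph{$\epsilon$-boundary} is a pair of b-divisors, written $\Delta=\bB+\bH$, where $\bH$ is semiample and the coefficients $b_\nu$ of $\bB$ lie in $[0,1-\epsilon]$ and have a common denominator. It is \emph{negative} if on some model $X$ the divisor $K_X+\Delta_X$ has no section, i.e., there is no form $\Theta$ such that
\[
A_\Theta(\nu)-1+\Delta(\nu)\geq0\qquad\text{for all prime divisors $\nu$ of $X$.}
\]
It is \emph{negative over $L$}, for $E\subset L\subset K$, if its restriction to $K/L$ is negative.
\end{dfn}

We allow $\bB$ to have infinite support, and we freely add principal $\Q$-divisors to $\bH$. If $\Delta$ is negative, so is $c\Delta$ for rational $c\in[0,1]$. If it is negative over $L$, it is negative over $E$. On a suitable high smooth model $X$, a general effective $D\sim_\Q\bH_X$ with small coefficients makes $(X,\bB_X+D)$ an $\epsilon$-lc pair. For a klt pair on a rationally connected variety, the log canonical divisor has a section as soon as it is pseudo-effective (\cite{Gon15}, together with \cite{HMX14}). Hence $\Delta$ is negative if and only if $K_X+\Delta_X$ fails to be pseudo-effective on some smooth model.

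Call a variety \emph{$\epsilon$-Fano} if it is geometrically an $\epsilon$-lc Fano variety of positive dimension. Such a variety is rationally connected \cite{Zha06}. We use the following results.

\begin{enumerate}
\item[(F1)] If an $\epsilon$-boundary $\Delta$ on $K/E$ is negative, there are an intermediate field $L$ and an $\epsilon$-Fano model $F$ of $K/L$, which is $\Q$-factorial of Picard rank~$1$ over $L$, such that $-(K_F+\Delta_F)$ is ample. See \cite[Cor.~1.3.3]{BCHM10}, and \cite{Pro21} for non-closed fields.
\item[(F2)] The $\epsilon$-Fano varieties $F$ of dimension $\leq s$ over an algebraically closed field form a bounded family \cite[Th.~1.1]{Bir21}. Thus for a bounded $R$ the divisor $-RK_F$ is very ample, and embeds $F$ in a projective space of bounded dimension with ideal generated in bounded degree. A general complete intersection curve $C$ for this embedding lies in the smooth locus, meets every prime divisor, and has $-K_F\cdot C$ bounded. The group $\Cl(F)$ has bounded rank and bounded torsion. Indeed, over $\C$ it is the quotient of $H^2$ of a resolution by the exceptional classes, and a bounded family has simultaneous resolutions over finitely many strata.
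\item[(F3)] There is a rational $t=t(s,\epsilon)\in(0,1)$ such that, for $F$ as in (F2) and effective $G$, $G'\sim_\Q-K_F$ with $(F,G)$ $\epsilon$-lc, the pair $(F,G+tG')$ is klt \cite[Th.~1.8]{Bir21}. In particular $(F,tG')$ is klt.
\end{enumerate}

For the rest of this section, let $k\subset L\subset K$, and let $F$ be an $\epsilon$-Fano model of $K/L$ of dimension $\leq s$. Let $\Delta=\bB+\bH$ be a negative $\epsilon$-boundary on $K/k$ which is not negative over $L$ and satisfies $K_F+\Delta_F\sim_\Q0$. Choose a form $\theta$ of $K/L$ with $\dv_F\theta+\Delta_F=0$ and a form $\omega$ of $L/k$, and set
\[
\alpha(\nu)=A_{\theta\wedge\omega}(\nu)+\bH(\nu).
\]
On a model $F'$ above $F$, the divisor $K_{F'}+\Delta_{F'}$ has a section, and this section must be $\theta$ up to a constant. Therefore
\begin{equation}\label{eq:horiz}
\alpha(\nu)\geq1-b_\nu\qquad\text{for all places $\nu$ of $K/L$,}
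\end{equation}
with equality for the prime divisors of $F$. For a place $e$ of $L/k$, let
\[
\bJ(e)=\inf_{\nu\mid e}\frac{\alpha(\nu)}{\mu(\nu)}-A_\omega(e),\qquad
\bP(e)=\inf_{\nu\mid e}\frac{\alpha(\nu)-1+b_\nu}{\mu(\nu)}-A_\omega(e)+1.
\]
These numbers do not depend on $\omega$. The b-divisor $\bJ$ is the moduli part in the canonical bundle formula for generalized pairs. Its defining infimum is attained, and it is the pull-back of a nef $\Q$-divisor on some model \cite[Th.~1.4]{Fil20}.

\begin{proposition}\label{prop:adj}
There is a rational $\delta=\delta(s,\epsilon)\in(0,\frac12]$ such that:
\begin{enumerate}
\item[(a)] The infimum defining $\bP(e)$ is attained. The coefficients of $\bP-\bJ$ lie in $[0,1-\delta]$ and have a common denominator.
\item[(b)] There is a semiample b-divisor $\bA$ such that $\bJ+\bA$ is semiample and big, and $\Delta_L=(\bP-\bJ)+(\bJ+\bA)$ is a negative $\delta$-boundary on $L/k$.
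\item[(c)] If $\Delta_L$ is negative over a subfield $E\subset L$, so is $\Delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) For $\nu\mid e$ we have
\begin{equation}\label{eq:mult}
\frac{\alpha(\nu)-1+b_\nu}{\mu(\nu)}-A_\omega(e)+1\geq\bJ(e)+1-\frac1{\mu(\nu)},
\end{equation}
so $\bP\geq\bJ$. Fix a morphism between models of $K$ and $L$. For almost all prime divisors $e$ of the base, $\bJ(e)=0$ and the fibre over $e$ shows $\bP(e)\leq0$. So $\bP$ is a b-divisor.

For the upper bound we may assume $k$ algebraically closed. Take a smooth model $S$ of $L$ containing $e$, and a high smooth model $W\to S$ of $K$ whose generic fibre dominates $F$, such that $\bB_W$, the divisors exceptional over $F$ and the fibre over $e$ have simple normal crossings. Let $G$ be obtained from $\bB_W+D$, with $D\sim_\Q\bH_W$ general, by raising to $1-\epsilon/2$ the coefficients of the horizontal divisors exceptional over $F$. By \eqref{eq:horiz}, on the generic fibre $K_W+G$ is equivalent to a combination of all these divisors with positive coefficients. Hence $(W,G)$ has a good minimal model $(Z,G_Z)$ over $S$ \cite[Th.~1.1]{HX13}, whose generic fibre is isomorphic to $F$ in codimension~$1$. Near the generic point of $e$, the pair $(Z,G_Z)$ is $\epsilon/2$-lc, $K_Z+G_Z$ is relatively trivial, and $-K_Z$ is relatively big. Birkar's theorem \cite[Th.~1.1]{Bir23}, applied over a general curve in $S$, says that under these conditions the log canonical threshold of the fibre over $e$ is at least some $\delta(s,\epsilon)>0$.

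The log discrepancy of $(Z,G_Z)$ at $\nu\mid e$ is $\alpha(\nu)-\nu(D)-c_0\mu(\nu)$ for a constant $c_0$. So $\inf\alpha/\mu\geq c_0+\delta$, whereas a component $\nu$ of the fibre of $Z$ has $(\alpha(\nu)-1+b_\nu)/\mu(\nu)=c_0$. This gives $\bP(e)\leq\bJ(e)+1-\delta$. By \eqref{eq:mult}, only places with $\mu(\nu)\leq1/\delta$ matter in the definition of $\bP(e)$. Since the values of $\alpha$, $\bB$ and $\bJ$ have a common denominator, (a) follows.
\smallbreak\noindent
(b) Let $\bA$ be the pull-back of a small ample $\Q$-divisor on a model to which $\bJ$ descends. We take it so small that $\Delta+\bA$ is still negative, say on the model $X$. Let $S$ be a model of $L$ containing every place that lies below a prime divisor of $X$. If $\omega$ were a section of $K_S+\bP_S+\bA_S$, then $\theta\wedge\omega$ would be a section of $K_X+\Delta_X+\bA_X$, by \eqref{eq:horiz} and the definition of $\bP$. So $\Delta_L$ is negative.
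\smallbreak\noindent
(c) Suppose $\Delta$ is not negative over $E$, and let $S$ be a model of $L/E$. Choose a model $X$ of $K/E$ containing the prime divisors of $F$ and, for each prime divisor $e$ of $S$, a place at which $\bP(e)$ is attained. A section of $K_X+\Delta_X$ has the shape $\theta\wedge\omega'$, and $\omega'$ is then a section of $K_S+\bP_S$. So $\Delta_L$ is not negative over $E$.
\end{proof}

\section{Actions of wide tori}\label{sec:actions}

From now until the end of Section~\ref{sec:main}, $T$ is a $\beta$-wide $k$-torus.

\begin{dfn}
A \emph{base} of a function field $K/k$ is a subfield $E=k'(\xi)$, where $k'/k$ is a function field and $\xi$ is a $T$-torsor over $k'$, such that $K/E$ is a rationally connected function field.
\end{dfn}

In this section we assume $K=k'(\xi)$, and $\Delta=\bB+\bH$ is an $\epsilon$-boundary on $K/k$. Since $\operatorname{Pic}\xi$ is torsion, we may add a principal $\Q$-divisor to $\bH$ so that $\Delta(\nu)=0$ for all prime divisors $\nu$ of $\xi$. We then say $\Delta$ is \emph{normalized}. Write $\bH(\nu)=-\nu(U)/n$. Then $U\subset k'[\xi]$, so the convex hull of the weights occurring in $U$ is a $\Gamma$-stable polytope $nQ$, and
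\begin{equation}\label{eq:h}
h_Q(v)=\bH(\nu_v)\qquad\text{for primitive $v\in N$.}
\end{equation}
The units of $k'[\xi]$ have weight $0$, so $Q$ depends only on $\Delta$ and $\xi$. We write $Q=Q(\Delta)$ and $\lambda(\Delta)=\lambda(Q)$. Clearly $\lambda(c\Delta)=c\lambda(\Delta)$.

If $\nu$ is a prime divisor of $\xi$, the elements of $U$ vanish along it to order $nb_\nu$. An equation of a geometric component of $\nu$ has at least two terms, so $2Q$ contains $b_\nu m$ for some nonzero $m\in M$. By \eqref{eq:small},
\begin{equation}\label{eq:coeff}
b_\nu\leq2\lambda(\Delta)/\beta\qquad\text{for every prime divisor $\nu$ of $\xi$.}
\end{equation}

\begin{proposition}\label{prop:gap}
There is a bounded integer $\lambda_0$ with the following property. If $k'/k$ has transcendence degree $\leq s$, if $\Delta$ is negative, and if $\lambda_0\leq\lambda(\Delta)\leq\epsilon\beta/2$, then $\Delta$ is negative over some base of $K$.
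\end{proposition}

We first construct a boundary on $k'$. Over $\overline k$, identify $K$ with $k'(M)$, and let $c_i\chi^{m_i}$ be the terms of the elements of a basis of $U$. For a place $e$ of $k'$ and $w\in N_\R$, set
\[
\phi_e(w)=-\frac1n\min_i\bigl(e(c_i)+\langle m_i,w\rangle\bigr),\qquad
\bD(e)=\min_w\phi_e(w),\qquad x_e=\phi_e-\bD(e).
\]
By linear programming duality, $n\bD(e)$ is the maximum of $-\sum t_ie(c_i)$ over the rational polytope defined by $t_i\geq0$, $\sum t_i=1$, $\sum t_im_i=0$. This polytope does not depend on $e$, so $\bD$ is semiample. Let $\delta_e$ be the smallest of $1-\epsilon$ and the numbers
\begin{equation}\label{eq:delta}
1-\frac{1-b_{(\mu e,v)}}\mu+x_e(v/\mu),
\end{equation}
where $(\mu e,v)$ runs over the monomial places above $e$. Only those with $\mu\leq1/\epsilon$ matter, so the $\delta_e$ have a common denominator. On each model almost all of them vanish, as the place $(e,0)$ shows. The function $\phi_e$ is intrinsically defined on the affine space of real monomial valuations extending $e$, so these data are Galois invariant. Thus $\Delta'=\sum\delta_ee+\bD$ is an $\epsilon$-boundary on $k'/k$.

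\begin{lemma}\label{lem:quot}
If $\Delta$ is negative and $1\leq\lambda(\Delta)\leq\epsilon\beta/2$, then $\Delta'$ is negative.
\end{lemma}

\begin{proof}
Suppose $\Delta'$ is not negative, and let $X$ be a model of $K$. There is a form $\omega$ of $k'$ with $A_\omega(e)+\bD(e)\geq1-\delta_e$ for every place $e$ below a prime divisor of $X$. We show that $\omega\wedge\Omega$ is a section of $K_X+\Delta_X$, which is a contradiction.

Let $\nu$ be a geometric prime divisor of $X$, with invariants $\mu$, $e$, $v=v_\nu$ and $\tau$ as in Section~\ref{sec:laurent}. We must show that $y=A_{\omega\wedge\Omega}(\nu)+\bH(\nu)$ is at least $1-b_\nu$. By \eqref{eq:small}, Lemma~\ref{lem:frob} applies to the elements of $U$ with $a=1/(n\epsilon)$. If $\mu>0$, it gives
\[
y\geq\mu\bigl(A_\omega(e)+\phi_e(v/\mu)\bigr)+(1-\epsilon)\tau
\geq\mu\bigl(1-\delta_e+x_e(v/\mu)\bigr)+(1-\epsilon)\tau.
\]
For $\tau\geq1$ this is at least $1$. For $\tau=0$ the place $\nu$ is monomial, and $y\geq1-b_\nu$ by \eqref{eq:delta}.

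If $\mu=0$, the lemma gives $y\geq h_Q(v)+(1-\epsilon)\tau$. This is at least $1$ if $v\neq0$ or $\tau\geq2$. If $v=0$, then $\nu$ has a centre on the smooth variety $\xi$ and $\tau$ is its log discrepancy. So in the remaining case $\nu$ is a prime divisor of $\xi$, and $y=1-b_\nu$ by normalization.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
By Lemma~\ref{lem:quot} and (F1), there are a subfield $k''\subset k'$ and an $\epsilon$-Fano model $F$ of $k'/k''$ with $-(K_F+\Delta'_F)$ ample. Let $\overline F$ be its extension to $\overline{k''}$, and let $e$ run over the prime divisors of $\overline F$. For the curve $C$ of (F2) we have $\Delta'_F\cdot C\leq\kappa$ with $\kappa$ bounded. In particular $\bD_F\cdot C\leq\kappa$, and $\delta_e\geq\frac12$ for at most $2\kappa$ divisors $e$. We take $\lambda_0$ larger than $(2\kappa+2)/\epsilon^2$, than the rank of $\Cl(\overline F)$ plus one, and than the order of its torsion subgroup. Note that $\beta\geq\lambda_0$.

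We claim that
\begin{equation}\label{eq:sharp}
x_e(w)+x_e(w')\geq h_Q(w-w')-2\kappa\qquad\text{for $w$, $w'\in N_\R$.}
\end{equation}
Choose terms with $m_j=-m_i$ and $\langle m_i,w'-w\rangle=nh_Q(w-w')$, and put $g=c_ic_j$. The divisor $\frac1n\dv g+2\bD_F$ is effective, of degree at most $2\kappa$ on $C$. Hence $e(g)/n+2\bD(e)\leq2\kappa$. Since $\phi_e(w)+\phi_e(w')\geq h_Q(w-w')-e(g)/n$, the claim follows. Two distinct points $v/\mu$, $v'/\mu'$ with $\mu$, $\mu'\leq1/\epsilon$ satisfy $h_Q(v/\mu-v'/\mu')\geq\epsilon^2\lambda_0$. So by \eqref{eq:sharp}, at most one such point has $x_e\leq1$.

Next, there is always a point $v_e\in N$ with $x_e(v_e)\leq1$. If $\delta_e<\frac12$, the minimum in \eqref{eq:delta} is attained with $\mu=1$, and this provides $v_e$. If $\delta_e\geq\frac12$, then $e$ has at most $2\kappa$ conjugates, so $\sigma$ fixes $e$. It acts on the real monomial valuations extending $e$ by an affine map with linear part $\sigma$, preserving the integral points and the convex function $\phi_e$. As $\sigma-1$ is an automorphism of $N$, this map has a unique fixed point $v_e$, which is integral. It is the barycentre of every orbit, so $x_e(v_e)=0$.

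If $\delta_e<1-\epsilon$, uniqueness shows that the minimum in \eqref{eq:delta} is attained at $(e,v_e)$. If $\delta_e=1-\epsilon$, then $x_e(v_e)=0$. In both cases
\begin{equation}\label{eq:compare}
b_{(e,v_e)}+\phi_e(v_e)\leq\delta_e+\bD(e).
\end{equation}

By uniqueness, the places $(e,v_e)$ form a Galois-stable family, and $v_e=0$ for almost all $e$. So $m\mapsto\sum_e\langle m,v_e\rangle e$ induces a Galois-equivariant homomorphism $M\to\Cl(\overline F)$. By the choice of $\lambda_0$, the group $\Cl(\overline F)$ has no automorphism of prime order $>\beta$, so $\sigma$ acts trivially on it. As $(\sigma-1)M=M$, the homomorphism is zero. Consequently, for each $m$, the eigenfunctions of weight $m$ that are units at all the places $(e,v_e)$ are the nonzero elements of a line over $\overline{k''}$. The sum of these lines is a Galois-stable graded algebra. It descends to the coordinate ring of a $T$-torsor $\xi''$ over $k''$ with $\xi''_{k'}=\xi$.

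Thus $E=k''(\xi'')$ is a base of $K$, and $F_E$ is a model of $K/E$. Every geometric prime divisor of $F_E$ comes either from a prime divisor of $\xi$, where $\Delta$ vanishes, or from one of the places $(e,v_e)$. By \eqref{eq:compare}, the trace of $\Delta$ on $F_E$ is at most $(\Delta'_F)_E$. Since $-(K_F+\Delta'_F)$ is ample, $\Delta$ is negative over $E$.
\end{proof}

\section{Lifting of torus actions}\label{sec:lift}

We return to the situation of Proposition~\ref{prop:adj}. In this section, bounds may also depend on a given number $\lambda_1\geq1$.

\begin{proposition}\label{prop:lift}
Suppose $L=k'(\xi)$ for a $T$-torsor $\xi$ over $k'$, and $\lambda(\Delta_L)\leq\lambda_1$. If $\beta$ exceeds a bound depending only on $s$, $\epsilon$, $\lambda_1$, then $F\simeq F_0\times_{k'}L$ for some $k'$-variety $F_0$. For the resulting presentation $K=k'(F_0)(\xi)$, the number $\lambda(\Delta)$ is bounded.
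\end{proposition}

The polytope $Q(\Delta_L)$ is not a point, because $\bJ+\bA$ is big. Enlarge it by a homothety to a polytope $Q$ with $1\leq\lambda(Q)\leq\lambda_1$, and put $h=h_Q$. By \eqref{eq:small}, we may assume $cQ\cap M=\{0\}$ for each of the finitely many bounded numbers $c$ that occur below.

Multiply $\theta$ by a formal root of an element of $L^\times$ so that $\bP(e)=0$ for all prime divisors $e$ of $\xi$. Then $\bJ(\nu_v)\leq h(v)$, by \eqref{eq:h} applied to $\Delta_L$ and to $\bA$. Only places trivial on $k'$ will be used, so we compute $\alpha$ with $\omega=\Omega$. We now \emph{mark} some valuations of $K/k'$.
\begin{itemize}
\item Above each prime divisor $e$ of $\xi$, mark a place $\nu$ at which $\bP(e)$ is attained, taking the fibre of a fixed model for almost all $e$. By \eqref{eq:coeff} we have $\bP(e)-\bJ(e)<\frac12$, so $\mu(\nu)=1$ by \eqref{eq:mult}. Hence $\alpha(\nu)=1-b_\nu$. We call these places \emph{inner}.
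\item Above each toric place $\nu_v$, mark a place at which $\bJ(\nu_v)$ is attained, and rescale it to a valuation $\nu$ extending $\nu_v$. Then $\alpha(\nu)\leq h(v)$. We call these valuations \emph{outer}.
\end{itemize}
Extend constants to $k_0=\overline{k'}$, so that $L$ becomes $k_0(M)$, and mark all extensions of the marked valuations.

Represent $\bH$ by the pull-back of a general effective divisor $D$, defined over $k$, on a high model. This changes $\theta$ but not $\alpha$. By \eqref{eq:horiz} the pair $(F,\Delta_F)$ is now $\epsilon$-lc. The form $\Theta=\theta\wedge\Omega$ satisfies $A_\Theta(\nu)=\alpha(\nu)-\nu(D)$, hence
\begin{equation}\label{eq:marked}
A_\Theta(\nu)\leq1\quad\text{for inner $\nu$,}\qquad A_\Theta(\nu)\leq h(v_\nu)\quad\text{for outer $\nu$.}
\end{equation}

Let $R$ and $t$ be as in (F2) and (F3). For a multiple $j$ of $R$, let $V_j$ be the $k_0(M)$-space of sections of $-jK_F$. For $\psi\in V_j$, the product $\psi\theta^j$ is a formal root of a rational function, with divisor $\dv\psi-j\Delta_F$ on $F$. At an inner place,
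\begin{equation}\label{eq:order}
\nu(\psi\theta^j)=o_\nu(\psi)+j\bigl(A_\Theta(\nu)-1\bigr),\qquad\text{where $o_\nu(\psi)=\nu(\psi\,\Omega^{-j})\in\Z$.}
\end{equation}
We call $\psi$ \emph{integral} if $o_\nu(\psi)\geq0$ for all inner $\nu$. We say $\psi$ has \emph{size $\rho$ and centre $u\in M_\Q$} if it is integral and
\[
\nu(\psi\theta^j)\geq\langle u,v_\nu\rangle-\rho h(v_\nu)\qquad\text{for all outer $\nu$.}
\]
Sizes and centres add under products. Multiplication by $\chi^m$ translates the centre by $m$, and the Galois group of $k'$ preserves sizes and acts on centres through $\Gamma$.

The next proof adapts a self-improving argument of Viehweg, in the form used by Popa and Schnell \cite{PS14}.

\begin{lemma}\label{lem:span}
The space $V_R$ is spanned by sections of bounded size.
\end{lemma}

\begin{proof}
Every nonzero $\psi\in V_R$ has an integral multiple, and we first check that an integral $\psi$ has some finite size. For small rational $\eta>0$, the form $\Theta'=\Theta\cdot(\psi\theta^R)^\eta$ has $A_{\Theta'}>0$ at all places of the generic fibre. A log resolution then yields an effective divisor $G$ on a smooth toric model such that $A_{\Theta'}(\nu)+\nu(G)>0$ for all $\nu$. Since $\nu_v(G)$ is at most a constant times $h(v)$, the assertion follows from \eqref{eq:marked}.

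Now suppose $V_R$ is spanned by sections $\psi_i$ of size $\rho$ and centres $u_i$. A general $k_0$-linear combination $\psi_0$ of the $\psi_i\chi^{-u_i}$ is defined over some $k_0(\frac1qM)$, and $\dv\psi_0$ is a general member of $|-RK_F|$. Let $\Phi$ be the geometric mean of the conjugates of $\psi_0\theta^R$ over $k_0(M)$, and let $Z$ be the average of the conjugates of $\dv\psi_0$. Put $c=1-t/R$. By (F3), Bertini's theorem and convexity, the pair $(F,(1+t)\Delta_F+cZ)$ is klt. Moreover $\nu(\Phi)\geq R(A_\Theta(\nu)-1)$ for inner $\nu$, and $\nu(\Phi)\geq-\rho h(v_\nu)$ for outer $\nu$.

For a rational section $\psi$ of $-RK_F$, the form $\Theta\cdot\psi\theta^R\cdot\Phi^{-c}$ has divisor $\dv\psi-(1+t)\Delta_F-cZ$ on $F$. So it has $A>0$ at all places of the generic fibre exactly when $\psi\in V_R$. By Lemma~\ref{lem:gen}, $V_R$ is spanned by sections $\psi$ for which there is $u\in M_\Q$ with
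\[
A_\Theta(\nu)+\nu(\psi\theta^R)-c\nu(\Phi)-\langle u,v_\nu\rangle+h(v_\nu)>0\qquad\text{for all $\nu$.}
\]
At an inner place $v_\nu=0$, and \eqref{eq:marked} and \eqref{eq:order} give $1+o_\nu(\psi)>0$. So $\psi$ is integral. The outer valuations show that $\psi$ has size $c\rho+2$. By iterating, we reach the size $2R/t+1$.
\end{proof}

\begin{lemma}\label{lem:rel}
Let $j$ and $\rho$ be bounded, and let $\psi_0,\dots,\psi_r\in V_j$ be nonzero sections of size $\rho$ and centres $u_i$ forming a minimal linearly dependent family. Then they satisfy a relation $\sum c_i\chi^{m_i}\psi_i=0$ with $c_i\in k_0^\times$, in which the differences of the points $m_i+u_i$ lie in a bounded multiple of $Q$.
\end{lemma}

\begin{proof}
Fix a primitive $v\in N$ and outer valuations $\nu_\pm$ above $\nu_{\pm v}$. We first show that every nonzero integral $\psi\in V_j$ satisfies
\begin{equation}\label{eq:upper}
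\nu_+(\psi\theta^j)+\nu_-(\psi\theta^j)\leq\frac{4j}th(v).
\end{equation}
The form $\Theta'=\Theta\cdot(\psi\theta^j)^{-t/j}$ has divisor $-(1-t)\Delta_F-\frac tj\dv\psi$ on $F$. By (F3), the space $W$ of Lemma~\ref{lem:gen} for $\Theta'$ is $k_0(M)$. Let $g\neq0$ and $u$ be given by that lemma. At inner places $A_{\Theta'}\leq1$, by \eqref{eq:marked} and \eqref{eq:order}. Hence $g\in k_0[M]$, and so $\nu_v(g)+\nu_{-v}(g)\leq0$. Adding the inequalities of Lemma~\ref{lem:gen} at $\nu_+$ and $\nu_-$ gives \eqref{eq:upper}.

Now write $\sum g_i\psi_i=0$, with $g_i\in k_0[M]$ having no common factor. Let $P$ be the convex hull of the Newton polytopes of the $g_i\chi^{u_i}$. Write $k_0(M)=k_v(z)$, where $k_v=k_0(v^\perp)$ and $z$ is a character with $\nu_v(z)=1$. Multiplying the $\psi_i$ by characters, we may assume $0\leq\langle u_i,v\rangle<1$. On the projective line over $k_v$, the $g_i$ define a subbundle $\cO(-w)\subset\cO^{r+1}$, and the width of $P$ in the direction $v$ is at most $w+1$. The quotient bundle has rank $r$ and degree $w$, so it has a nonzero section vanishing to order at least $w/r$ at $z=0$.

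The generic fibre of this quotient is the span of the $\psi_i$. Our section is thus a nonzero $\psi\in V_j$ which, locally on the line, is a combination of the $\psi_i$ with regular coefficients. After multiplication by an element of $k_v^\times$ it is integral, and
\[
\nu_+(\psi\theta^j)\geq w/r-\rho h(v),\qquad\nu_-(\psi\theta^j)\geq-1-\rho h(v).
\]
As $h(v)\geq1$, it follows from \eqref{eq:upper} that $w+1\leq c\,h(v)$ with $c=r(4j/t+2\rho+2)$. This number is bounded because $r\leq\dim V_j$. Since $v$ is arbitrary, $P-P\subset cQ$. In particular each $g_i$ is a monomial.
\end{proof}

\begin{lemma}\label{lem:centre}
The space $V_R$ is spanned by sections of bounded size and centre~$0$.
\end{lemma}

\begin{proof}
Give $M_\R/M$ the $\Gamma$-invariant distance defined by the norm with unit ball $Q$. Take a basis $\psi_1,\dots,\psi_r$ of $V_R$ as in Lemma~\ref{lem:span}, and let $u$ be the centre of one of its elements. Lemma~\ref{lem:rel}, applied to the Galois conjugates of that element, shows that the orbit of $u$ under $\langle\sigma\rangle$ in $M_\R/M$ is covered by $r$ sets of bounded diameter $c$. Join two points of the orbit if their distance is at most $c$. The resulting graph has at most $r\leq\beta$ components, so $\sigma$ preserves each of them. Hence the graph is connected, and the orbit has diameter at most $c'=2rc$.

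Since $\sigma-1$ is an automorphism of $M$, we may translate $u$ by an element of $M$ so that $\sigma u-u\in c'Q$. If $\sigma^iu-u\in c'Q$, then $\sigma^{i+1}u-u$ lies in $2c'Q$ and in $M+c'Q$. It therefore lies in $c'Q$, because $3c'Q\cap M=\{0\}$. Averaging over $i$ gives $u\in c'Q$. So the centre may be replaced by $0$ at the cost of increasing the size by $c'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Let $\rho$ be the bound of Lemma~\ref{lem:centre}, and let $V^0\subset V_R$ be the $k_0$-space of sections of size $\rho$ and centre $0$. It is Galois-stable and spans $V_R$. By Lemma~\ref{lem:rel}, every minimal linear relation among products of a given bounded number of elements of $V^0$ can be written with coefficients in $k_0$. Hence $V_R=V^0\otimes_{k_0}k_0(M)$, and by (F2) the ideal of $F$ in the embedding given by $V^0$ is defined over $k_0$. Galois descent yields $F=F_0\times_{k'}L$. Here $F_0$ is $\epsilon$-Fano, and $V^0=g\cdot H^0(F_0,-RK_{F_0})\otimes k_0$ for some $g\in L^\times$.

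Let $\nu$ be a marked valuation above a place $e$. Let $a(\nu)$ be its log discrepancy for the pair $(F_0\times S,F_0\times e)$, where $S$ is a smooth model containing $e$. This pair is plt over the generic point of $e$. So $a(\nu)\geq0$, with equality only for $\nu=F_0\times e$. For a general $\psi\in V^0$ we have
\begin{align*}
o_\nu(\psi)&=e(g)-Ra(\nu)&&\text{for inner $\nu$,}\\
\nu(\psi\theta^R)&=e(g)+R\bigl(A_\Theta(\nu)-a(\nu)\bigr)&&\text{for outer $\nu$.}
\end{align*}
The first formula shows $g\in k'[\xi]$. The second gives
\[
-\nu_v(g)+Ra(\nu)\leq(\rho+R)h(v)\qquad\text{for outer $\nu$ above $\nu_v$.}
\]
So the weights of $g$ lie in $(\rho+R)Q$, and $g\in k'$. It follows that the inner places are the divisors $F_0\times e$, and that $a(\nu)\leq(1+\rho/R)h(v_\nu)$ for outer $\nu$.

Every prime divisor of $\xi_{k'(F_0)}$ is thus a prime divisor of $F$ or an inner place, and in both cases $\alpha(\nu)=1-b_\nu$. If $\theta_0$ is a form of $F_0$, adding $\dv(\theta/\theta_0)$ to $\bH$ therefore normalizes $\Delta$. By \eqref{eq:h},
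\[
h_{Q(\Delta)}(v)=\alpha(\nu_0),\qquad\text{where $\nu_0=F_0\times\nu_v$.}
\]
To estimate this for a given $v$, choose $D$ anew so that $\nu_0(D)=0$. This affects neither $\alpha$ nor $a$, and \eqref{eq:marked} still holds. Let $G$ be the closure of $\Delta_F$ in $F_0\times S$, and let $\nu$ be an outer valuation above $\nu_v$. Then
\[
A_\Theta(\nu)=a(\nu)+\alpha(\nu_0)-\nu(G).
\]
Over the generic point of $\nu_v$, the restriction of $G$ to the fibre is effective and $\Q$-linearly equivalent to $-K_{F_0}$. By (F3) and inversion of adjunction \cite[Th.~5.50]{KM98}, we have $t\nu(G)\leq a(\nu)$. Hence $\alpha(\nu_0)\leq h(v)+a(\nu)/t$, which is at most a bounded multiple of $h(v)$.
\end{proof}

\section{Varieties fibred over a wide torus}\label{sec:main}

We now combine the two preceding sections.

\begin{theorem}\label{thm:dich}
Given $s$ and $\epsilon$, there are numbers $\beta$ and $\lambda^*$ with the following property. Let $T$ be a $\beta$-wide $k$-torus of dimension $d$. Let $K/k$ be a rationally connected function field of transcendence degree $\leq d+s$ which has a base, and let $\Delta$ be a negative $\epsilon$-boundary on $K$. Then at least one of the following holds:
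\begin{enumerate}
\item[(a)] $\Delta$ is negative over some base of $K$;
\item[(b)] $K=k'(\xi)$ for some $T$-torsor $\xi$, and for this presentation $\lambda(\Delta)\leq\lambda^*$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on $s$, for all $\epsilon$ at once. Assume (a) fails. Let $\Sigma$ be the set of $c\in(0,1]$ such that $K_F+c\Delta_F\sim_\Q0$ for some $\epsilon$-Fano model $F$ of some $K/L$, where $L$ contains a base of $K$. Such an $F$ has dimension $\leq s$. For the curve $C$ of (F2) we have $c=(-K_F\cdot C)/(\Delta_F\cdot C)$. The numerator is a bounded integer. The denominator lies in $\frac1n\Z$, where $n$ is a common denominator for $\Delta$. So $\Sigma$ has a largest element $c$ unless it is empty, in which case we put $c=0$.

We claim that
\begin{equation}\label{eq:max}
\text{for rational $c'\in[c,1]$, the boundary $c'\Delta$ is not negative over any base.}
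\end{equation}
Otherwise (F1) gives a model $F$ of Picard rank~$1$ over a field $L$ containing a base, with $-(K_F+c'\Delta_F)$ ample. Since (a) fails, $\Delta$ is not negative over $L$, so $K_F+\Delta_F$ is nef. This produces an element of $\Sigma$ larger than $c'$.

Next we find a presentation $K=k'(\xi)$ for which $\lambda(c\Delta)$ is bounded. If $c=0$, then by \eqref{eq:max} the zero boundary is not negative over the given base $E$. As $K/E$ is rationally connected, this forces $K=E$, and there is nothing more to prove. This covers $s=0$. If $c>0$, apply Proposition~\ref{prop:adj} to $c\Delta$ and to a model $F$ of $K/L$ realizing $c$. We get a negative $\delta$-boundary on $L$. The field $L$ has a base, and transcendence degree $<d+s$. Every base of $L$ is a base of $K$ by \cite{GHS03}. So by \eqref{eq:max} and Proposition~\ref{prop:adj}(c), alternative (a) fails for $L$. By induction (b) holds for $L$, and Proposition~\ref{prop:lift} gives the required presentation.

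Let $\lambda^*\geq\lambda_0$ be a bounded integer with $\lambda(c\Delta)\leq\lambda^*$, and take $\beta\geq2\lambda^*/\epsilon$. If $\lambda(\Delta)>\lambda^*$, there is a rational $c'\in[c,1]$ with $\lambda(c'\Delta)=\lambda^*$. Proposition~\ref{prop:gap}, applied to $c'\Delta$, then contradicts \eqref{eq:max}. So (b) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wide}]
Take $\beta$ and $\lambda^*$ from Theorem~\ref{thm:dich} with $\epsilon=\frac12$, and enlarge $\beta$ so that $\beta\geq2\lambda^*$. The field $K=k(X)$ is rationally connected \cite{GHS03} and has the base $k(T)$. Suppose $Y\times\PP^{s+1}$ is a smooth model of $K$. Let $H$ be a very ample divisor on it which has degree $1$ on the lines of $\PP^{s+1}$. Let $\Delta$ be the boundary with $\bB=0$ and $\bH$ the pull-back of $(s+1)H$. It is negative, since $K_{Y\times\PP^{s+1}}+(s+1)H$ has degree $-1$ on those lines.

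Let $Z$ be a high smooth model of $K/E$ for a base $E$. Then $\dim Z\leq s$, and $H$ is nef and big on $Z$. By Kawamata--Viehweg vanishing, $h^0(K_Z+jH)$ is for $j\geq1$ a nonzero polynomial in $j$ of degree $\leq s$. So it is nonzero for some $j\leq s+1$, and $K_Z+(s+1)H$ has a section. Thus (a) fails, and (b) holds.

Over $\overline{k'}$, the linear system $|H|$ is given by Laurent polynomials without common factor. The convex hull of their exponents is a translate of $\frac1{s+1}Q(\Delta)$. It is not a point, because the ratios of these polynomials generate the function field. So $2Q(\Delta)$ contains a nonzero element of $M$. Since $2\lambda(\Delta)\leq\beta$, this contradicts \eqref{eq:small}.
\end{proof}

\section{Examples of stably rational varieties of large level}

\subsection{Case of tori}\label{subsec:tori}

Let $n=pq$ for distinct odd primes $p$, $q$, and let $\zeta$ be a primitive $n$-th root of unity. The field $\Q(\zeta)^+$ has degree $g=\varphi(n)/2\geq n/4$. The extension $\Q(\zeta)/\Q(\zeta)^+$ is unramified at all finite primes. Hence the discriminant $D$ of $\Q(\zeta)^+$ satisfies
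\[
D^{1/g}=n\,p^{-1/(p-1)}q^{-1/(q-1)}\geq n/3,
\]
and the ring
\[
\Lambda=\Z[\zeta]\oplus\Z[\zeta]j,\qquad j^2=-1,\quad j\zeta=\zeta^{-1}j,
\]
is a maximal order of discriminant~$1$ in a totally definite quaternion algebra over $\Q(\zeta)^+$. Let $\Gamma=\langle\zeta,j\rangle\simeq C_n\rtimes C_4$. Each nonzero left ideal $M$ of $\Lambda$ is a faithful $\Gamma$-lattice. Since $\zeta-1$ is a unit, $M$ satisfies (a) and (b) of Definition~\ref{dfn:wide} with $\sigma=\zeta$, as soon as $p$, $q>\beta$.

\begin{lemma}\label{lem:stable}
If $M$ is stably free over $\Lambda$, every torus with character lattice $M$, the Galois group acting through $\Gamma$, is stably rational.
\end{lemma}

\begin{proof}
Call a lattice $A$ \emph{quasi-permutation} if there is an exact sequence $0\to A\to P\to P'\to0$ with $P$, $P'$ permutation lattices. By Hilbert's Theorem~90, the corresponding torus $T_A$ is then stably rational. Suppose the acting group $G$ has order prime to a prime $\ell$, and let $I_\ell\subset\Z[C_\ell]$ be the augmentation ideal. In the exact sequence of $(G\times C_\ell)$-lattices
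\[
0\to A\otimes I_\ell\to P[C_\ell]\to P\oplus P'[C_\ell]\to P'\to0,
\]
multiplication by $|G|$ and by $\ell$ on $P'$ both lift through the last map. So this map splits, and $A\otimes I_\ell$ is quasi-permutation. (This is classical; see \cite{Vos98} or \cite{FHY26}.) Hence the $C_{2n}$-lattice $\Z[\zeta]\simeq I_2\otimes I_p\otimes I_q$ is quasi-permutation, and so is the induced $\Gamma$-lattice $\Lambda$. Finally, $T_M\times T_\Lambda^r\simeq T_\Lambda^{r+1}$ for some $r$.
\end{proof}

\begin{proposition}\label{prop:count}
Given $\beta$, for all sufficiently large $n=pq$ there is a stably free left ideal of $\Lambda$ satisfying condition~\emph{(c)} of Definition~\ref{dfn:wide}.
\end{proposition}

\begin{proof}
An ideal is stably free exactly when its reduced norm is trivial in the narrow class group, and all fibres of the reduced norm on ideal classes have the same mass \cite[\S\S3 and~5]{SV19}. By Eichler's mass formula, the stably free classes have mass
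\[
2(2\pi)^{-2g}\,\zeta_{\Q(\zeta)^+}(2)\,D^{3/2}\,h/h^+,
\]
where $h$ and $h^+\leq2^gh$ are the class number and the narrow class number. Their number is at least their mass, hence at least $(c_1n^{3/2})^g$ for an absolute constant $c_1>0$.

Suppose (c) fails for $M$, so that $|\langle\gamma m,v\rangle|\leq\beta$ for some nonzero $m$, $v$ and all $\gamma$. The map
\[
f\colon M\to\Lambda,\qquad f(x)=\sum_{\gamma\in\Gamma}\langle\gamma^{-1}x,v\rangle\gamma,
\]
is $\Lambda$-linear. Put $y=f(m)$. Computed in $\Q[\Gamma]$, the sum defining $y$ lies in the simple factor $\Lambda_\Q$. Plancherel's formula therefore gives
\[
0<\operatorname{Tr}(\Nrd y)=n\sum_\gamma\langle\gamma m,v\rangle^2\leq4n^2\beta^2.
\]
By the inequality of arithmetic and geometric means, the absolute norm of $\Nrd y$ is at most $B=(16n\beta^2)^g$. Hence
\[
[\Lambda:f(M)]\cdot[M:\Lambda m]=[\Lambda:\Lambda y]\leq B^2.
\]
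So $M$ is isomorphic to a fractional left ideal which is contained in $\Lambda$, or contains $\Lambda$, with index at most $B$. Inversion followed by conjugation exchanges these two kinds of ideals and preserves the index.

The sum of $[\Lambda:I]^{-z}$ over the nonzero left ideals $I\subset\Lambda$ equals $\zeta_{\Q(\zeta)^+}(2z)\zeta_{\Q(\zeta)^+}(2z-1)$, see \cite[\S26.3]{Voi21}. For $z=\frac54$ this is at most $\bigl(\zeta_\Q(\frac52)\zeta_\Q(\frac32)\bigr)^g<4^g$. The number of classes for which (c) fails is thus at most $2\cdot4^gB^{5/4}\leq(c_2n^{5/4})^g$, where $c_2$ depends only on $\beta$. For large $n$ this is less than $(c_1n^{3/2})^g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tori}]
Take $\beta$ from Theorem~\ref{thm:wide}, and then $M$ from Proposition~\ref{prop:count} with $p$, $q>\beta$. Being a semidirect product of abelian groups, $\Gamma$ is a Galois group over $k$, see \cite[Ch.~16]{FJ08}. The resulting torus $T$ is $\beta$-wide, and it is stably rational by Lemma~\ref{lem:stable}. By Theorem~\ref{thm:wide}, $T\times\Af^s$ is not birational to $\Af^{d-1}\times\Af^{s+1}$.
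\end{proof}

\subsection{Case of complex varieties}\label{subsec:complex}

We now prove Theorem~\ref{thm:complex}. We construct two stably rational varieties and show that at least one of them has level greater than $s$. Choose $\Gamma$ and $M$ as in the preceding proof, with $s+1$ in place of $s$.

A connected branched $\Gamma$-cover of $\PP^1_\C$ defines a stably rational torus $T$ over $\C(\PP^1)$. Let $X'\to\PP^1$ be a smooth projective complex variety whose generic fibre is birational to $T$. Then $X'$ is stably rational. If $X'\times\PP^s$ is not rational we are done, so assume it is rational.

Let $f$, $g$, $h$ be general forms on $\PP^2\times\PP^1$ of bidegrees $(3,0)$, $(1,1)$ and $(4,1)$, and consider the hypersurface $fg+th=0$ over $\C[[t]]$. Its only singularities are the ordinary double points $t=f=g=h=0$. Blowing up the divisor $t=f=0$ gives a projective strictly semistable family $\mathcal B$, with a morphism to $\PP^1$. Its generic fibre is a rational surface. Its special fibre is $B_1\cup B_2$, where $B_2$ is rational and $B_1$ is birational over $\PP^1$ to $C\times\PP^1$, for the elliptic curve $C=\{f=0\}$. The double curve $B_{12}$ is isomorphic to $C$ and dominates $\PP^1$.

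Compose $\mathcal B\to\PP^1$ with a general automorphism of $\PP^1$. Then $B_1$, $B_2$ and $B_{12}$ are smooth over the branch points of the $\Gamma$-cover and over the critical values of $X'\to\PP^1$. Consequently $\mathcal X=\mathcal B\times_{\PP^1}X'$ is strictly semistable, with irreducible strata $X_I=B_I\times_{\PP^1}X'$. Moreover $B_{12}\to\PP^1$ and the $\Gamma$-cover have disjoint branch loci, so they are linearly disjoint. The torus $T$ therefore still has Galois group $\Gamma$ over $k=\C(B_{12})$.

Let $X$ be the geometric generic fibre of $\mathcal X$. It is birational to a stably rational torus over the function field of a rational surface, so it is stably rational. Suppose $X\times\PP^s$ is rational. The specialization map of Kontsevich and Tschinkel \cite{KT19} (see \cite{NO21} for the version over Puiseux series) sends the birational type of the generic fibre of a proper strictly semistable family with strata $X_I$ to $\sum_I(-1)^{|I|-1}[X_I\times\PP^{|I|-1}]$, in the free abelian group on birational types over $\C$. We obtain
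\[
[X_1\times\PP^s]+[X_2\times\PP^s]=[\PP^{d+2+s}]+[X_{12}\times\PP^{s+1}].
\]
Now $X_2$ is stably rational, whereas $X_{12}$ maps onto an elliptic curve. Hence $X_{12}\times\PP^{s+1}$ is birational to $X_1\times\PP^s$. The latter is birational to $C\times X'\times\PP^s$, and so to $C\times\PP^{d+1+s}$. The projections of $X_{12}\times\PP^{s+1}$ and $C\times\PP^{d+1+s}$ to $B_{12}$ and $C$ are the Albanese maps, which every birational map respects. It follows that $T_k\times\PP^{s+1}$ is rational over $k$, contrary to Theorem~\ref{thm:wide}.

So $X\times\PP^s$ is not rational. The algebraic closure of $\C((t))$ is isomorphic to $\C$, so $X$ may be viewed as a complex variety. This proves Theorem~\ref{thm:complex}.

\end{document}
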